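\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Noncoprime fixed point free action of an abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20D10, 20D15, 20D45}
\keywords{solvable group, automorphism, Fitting height, fixed point free action, regular orbit}

\begin{abstract}
Let $A$ be a finite nilpotent group acting on a finite group $G$ with $C_G(A)=1$. The Fitting height conjecture predicts that the Fitting height $h(G)$ is at most the composition length $\ell(A)$. We prove the conjecture for every abelian group $A$, with no condition on the orders of $A$ and $G$.

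More generally, if an abelian group $A$ acts on a solvable group $G$ and all $A$-invariant subgroups have $A$-invariant Sylow subgroups, then $h(G)\leq \ell(A)+\cc(G;A)$, where $\cc(G;A)$ is the number of trivial $A$-composition factors of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that a finite solvable group $A$ acts on a finite solvable group $G$. Denote by $h(G)$ the Fitting height of $G$ and by $\ell(A)$ the composition length of $A$. Thompson \cite{Tho} showed that $G$ is nilpotent if $|A|$ is prime and $C_G(A)=1$. For coprime actions, the inequality $h(G)\leq\ell(A)$ was then derived from $C_G(A)=1$ by Shult \cite{Shult} for abelian $A$, apart from some exceptional primes, and for much larger classes of groups by Berger \cite{Ber} and Turull \cite{Tur86}. Under a regular orbit hypothesis Turull \cite{Tur90} obtained the more general bound $h(G)\leq \ell(A)+\ell(C_G(A))$.

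Without coprimeness there is no bound at all unless $A$ is nilpotent, as Bell and Hartley \cite{Bell} showed. For nilpotent $A$, Dade \cite{Dade} gave a bound exponential in $\ell(A)$. The expected answer is the following.

\medskip
\textbf{Conjecture.} \textit{Let $A$ be a nilpotent group acting on a finite group $G$ with $C_G(A)=1$. Then $h(G)\leq\ell(A)$.}
\medskip

Most work on the noncoprime case concerns abelian $A$. The conjecture is known when $A$ is abelian of squarefree exponent prime to $6$ and $|G|$ is odd \cite{EG08}. When $G$ has abelian Sylow $2$-subgroups, it is known for $A$ abelian of order a product of three odd primes \cite{EGS} and for $A$ cyclic of order $p^nq$ prime to $6$ \cite{Erc}. For arbitrary cyclic $A$, Jabara \cite{Ja} proved $h(G)\leq 7\ell(A)^2$, and Ercan and G\"ulo\u{g}lu \cite{EG23} proved $h(G)\leq2\ell(A)$ when $|G|$ is odd. Other results restrict the action. Ercan, G\"ulo\u{g}lu and Jabara \cite{EGJ} treat \emph{good} actions, in which $H=[H,B]C_H(B)$ for all $B\leq A$ and all $B$-invariant $H\leq G$. G\"ulo\u{g}lu and Ercan \cite{GE} obtain $h(G)\leq 2\ell(A)$ when the Hall $\pi(A)$-subgroups of $G$ are nilpotent.

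In this paper we settle the abelian case completely.

\medskip
\textbf{Theorem A} (Corollary \ref{fpf}). \textit{Let $A$ be a finite abelian group acting on a finite group $G$ with $C_G(A)=1$. Then $G$ is solvable and $h(G)\leq\ell(A)$.}
\medskip

The bound is attained for every $A$, already by coprime actions (see \cite{Tursur}). Following \cite{EG23,GE}, let $\cc(G;A)$ be the number of trivial factors in an $A$-composition series of $G$. Theorem A is a special case of the following noncoprime version of Turull's bound.

\medskip
\textbf{Theorem B} (Theorem \ref{main}). \textit{Let $A$ be a finite abelian group acting on a finite solvable group $G$. Suppose that every $A$-invariant subgroup of $G$ has an $A$-invariant Sylow $p$-subgroup for every prime $p$. Then $h(G)\leq \ell(A)+\cc(G;A)$.}
\medskip

This should be compared with the bound $2\ell(A)+\cc(G;A)$ proved in \cite{EG23} for $A$ cyclic, $|G|$ odd and $A$ normalizing a Sylow system. Good actions satisfy the Sylow hypothesis, which gives the following.

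\medskip
\textbf{Corollary} (Corollary \ref{good}). \textit{If the action of an abelian group $A$ on a solvable group $G$ is good, then $h(G)\leq\ell(A)+\ell(C_G(A))$.}
\medskip

We work with towers in the sense of Dade \cite{Dade} and Turull \cite{Tur84}. In each layer we choose one irreducible constituent, and we show that the centralizers of these constituents in $A$ decrease quickly enough. The main obstacle is that a $q$-subgroup of $A$ may have only short orbits on a $q$-layer. We overcome it by moving two points at once (Theorem \ref{generic}). One move puts the constituent of the next layer in general position and prepares the constituent of the layer after it. Extraspecial layers require Hall--Higman type results, which are proved in Section 4. The idea of finding regular submodules through characters of the preceding layer comes from the coprime theory, and is used in \cite[Theorem 2.5]{EG23}. Commutativity of $A$ is used throughout, and we do not settle the conjecture for nonabelian nilpotent $A$.

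All groups are finite, and from now on $A$ is abelian. We write $A=A_q\times A_{q'}$ and $b=b_qb_{q'}$ for $b\in A$, and put $\ell(A:B)=\ell(A/B)$.

\section{Towers and kernels}

This section describes the sections of $G$ with which we work. For a $q$-group $X$ put $\widetilde X=X/\Phi(X)$. If $A$ acts on $X$, then $\cc(X;A)=\ell(C_X(A_{q'}))$. A \emph{kernel of $R$ on} a completely reducible $R$-module $V$ is the kernel of a nontrivial irreducible submodule. The \emph{$K$-component} of $V$ is the sum of the irreducible submodules with kernel $K$.

\begin{definition}
A \emph{tower} of height $h$ is a sequence $S_1,\dots,S_h$ of $A$-invariant subgroups of $G$ such that $S_i$ is a $p_i$-group, $p_i\ne p_{i+1}$, $S_i$ normalizes $S_j$ for $i<j$, and the groups $P_i=S_i/T_i$ are nontrivial. Here $T_h=1$ and $T_i=C_{S_i}(P_{i+1})$ for $i<h$.
\end{definition}

The next result is essentially known; compare \cite{Tur84} and \cite[Section 4]{GE}.

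\begin{proposition}\label{tower}
Under the hypotheses of Theorem B, a nontrivial group $G$ has a tower of height $h=h(G)$ such that
\begin{itemize}
\item[(a)] $P_1$ is an irreducible $A$-module;
\item[(b)] $[P_i,S_{i-1}]=P_i$ and $[\Phi(P_i),S_{i-1}]=1$ for $i\geq2$;
\item[(c)] $\sum_i\cc(P_i;A)\leq\cc(G;A)$.
\end{itemize}
\end{proposition}

\begin{proof}
A tower in a quotient of $G$ lifts to $G$: take an invariant Sylow $p_h$-subgroup of the preimage of the last term, and continue inside its normalizer by the Frattini argument.

The groups $O_{p'}(G)$, for $p$ dividing $|F(G)|$, intersect trivially, so $h(G/O_{p'}(G))=h$ for one such $p$. We show by induction on $|G|$ that this equality yields a tower of height $h$ with $p_h=p$. We may assume that $O_{p'}(G)=1$ and $h>1$. Then $F(G)$ is a $p$-group containing its centralizer, and $G/F(G)$ has a tower of height $h-1$ whose last prime is not $p$. Lift it and append $F(G)$.

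Now take a tower with $\sum|S_i|$ least. Then (a) holds. If (b) holds below $i$, we may replace $S_i$ by any $S_1\cdots S_{i-1}A$-invariant subgroup whose image in $P_i$ is not centralized by $S_{i-1}$, and still have a tower. This gives (b), and also $S_i=[S_i,S_{i-1}]$. Hence $S_i\leq F_{h-i+1}(G)$. Downward induction on $i$ shows that $S_i\cap F_{h-i}(G)\leq T_i$. So $P_i$ is a section of $F_{h-i+1}(G)/F_{h-i}(G)$, and (c) follows.
\end{proof}

Let a $q'$-group $R$ act on a $q$-group $X\ne1$ with $[X,R]=X$ and $[\Phi(X),R]=1$. The three subgroups lemma gives $\Phi(X)\leq Z(X)$. It follows that $\Phi(X)=X'$ is elementary abelian, and that $X$ has exponent $q$ if $q$ is odd.

Let $K$ be a proper normal subgroup of $X$ such that $E=X/K$ has cyclic center. Put $\hat X=X/(K\cap X')$ and $W=[Z(\hat X),R]$. Then $|\hat X'|\leq q$ and $Z(\hat X)=\hat X'\times W$, where $W$ embeds in $\widetilde X$. The image $\hat K$ of $K$ has index $q$ in $Z(\hat X)$. Thus $E$ has order $q$ or is extraspecial. Moreover $R$ acts without fixed points on
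\[
U=E/Z(E)=\hat X/Z(\hat X),
\]
preserving the commutator form and, if $q=2$, the quadratic form. In particular $E\not\cong D_8$.

\begin{definition}\label{centered}
We call $K$ \emph{centered} if $\hat K=W$. In this case $E$ is extraspecial, $R$ normalizes $K$, and we say that $K$ \emph{lies over} each kernel of $R$ on $U$. If $K$ is not centered, it \emph{lies over} the kernel of each irreducible $R$-submodule of $W$ not contained in $\hat K$.
\end{definition}

\begin{lemma}\label{over}
Let $K$ lie over $K^+$, and let $J\trianglelefteq R$ normalize $K$. If $J$ centralizes $E$, then $J\leq K^+$. If $K$ is not centered, it suffices that $J$ centralizes $Z(E)$.
\end{lemma}

\begin{proof}
The centered case is clear. Otherwise $[W,J]\leq\hat K$. So for an irreducible submodule $W_1\not\leq\hat K$ of $W$, the submodule $[W_1,J]$ is proper, hence trivial.
\end{proof}

\begin{lemma}\label{select}
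Let $H$ be a group of automorphisms of a $q$-group $P$, with a normal $q'$-subgroup $R$ centralizing $\Phi(P)$. Let $M=P_0/\Phi(P)$ be an irreducible $H$-submodule of $\widetilde P$ with $[M,R]\ne0$, and put $X(M)=[P_0,R]$. Then $\widetilde{X(M)}\cong M$, and $O_q(H/C_R(M))$ centralizes $X(M)$.
\end{lemma}

\begin{proof}
The first claim follows from coprime action, and $C_R(M)$ centralizes $X(M)$. The group $O_q(H/C_R(M))$ centralizes both $M$ and $R/C_R(M)$. Now apply the three subgroups lemma.
\end{proof}

\section{Generic points}

An abelian $q$-group acting faithfully in characteristic $q$ need not have a regular orbit. For instance, let $b\in\F_q^n$ act on $\F_q\oplus\F_q^n$ by $(t,v)\mapsto(t+b\cdot v,v)$. Every orbit has length at most $q$, although the dual module has a regular orbit. We first show that this cannot happen when the action is detected by a normal $q'$-subgroup.

\begin{lemma}\label{proper}
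Let an abelian $q$-group $B$ act on an $r$-group $F$, where $r\ne q$ and $F'$ is central and elementary abelian. Let $V\neq0$ be an $FB$-module in characteristic $q$, and let $D\leq B$. Suppose that
\[
D=\{b\in B:[F,b]\leq C_F(V_0)\}
\]
for every irreducible $F$-submodule $V_0$ of $V$. Then $\sum_{b\in B\setminus D}C_V(b)\ne V$.
\end{lemma}

\begin{proof}
We may extend the field to its algebraic closure and pass to an irreducible quotient. Then $D$ acts trivially, since it centralizes the image of $F$, so we may assume $D=1$. It is enough to consider elements of order $q$. So we may also assume that $B$ is elementary abelian, with $V$ again irreducible. It now suffices to find a $B$-quotient of $V$ that is cyclic and faithful. Indeed, every vector outside the radical of such a module generates it, and so is fixed by no $b\ne1$.

We have $V=\mathrm{Ind}_{FB_0}^{FB}V_0$ with $V_0$ irreducible for $F$. Induction preserves cyclicity and faithfulness, so we may assume $B=B_0\neq1$ and $C_F(V_0)=1$. Then $B$ centralizes $Z(F)$ and acts faithfully on the symplectic space $U=F/Z(F)$. This space is the orthogonal sum of $C_U(B)$ and the spaces $U_H=[C_U(H),B]$, where $H$ runs over the maximal subgroups of $B$. Correspondingly $F$ is a central product and $V_0$ is a tensor product. An invariant irreducible module for a central factor has a unique extension to its product with $B$. Hence the tensor decomposition is one of $B$-modules, and $B$ has kernel $H$ on the factor belonging to $U_H\neq0$.

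Choose $\ell(B)$ of these subgroups $H$ with trivial intersection, so that $B\cong\prod B/H$. Map each corresponding factor onto a Jordan block of size $2$, and every other factor onto the trivial module. The resulting quotient is cyclic and faithful.
\end{proof}

\begin{theorem}\label{generic}
Let $Q$ be a $q$-group and $R$ an $r$-group of automorphisms of $Q$ centralizing $\Phi(Q)$, where $r\ne q$. Suppose that both groups have central elementary abelian Frattini subgroups, and that $A$ acts on $QR$ normalizing $Q$ and $R$. Let $\omega,\omega'$ be points of two $QA$-sets, with $Q$-orbits $\Omega,\Omega'$. Let $B$ be the stabilizer of $\Omega$ in $A$, put $F=[R,B_q]$, and suppose that the action of $QB$ on $\Omega$ extends to $QFB$. Then for any prime $p\ne q$ there is $x\in Q$ such that
\begin{itemize}
\item[(a)] if $b\in A$ fixes $\omega x$, then $b_{q'}$ and $[R,b_q]$ fix $\Omega$ pointwise;
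\item[(b)] if $b\in A_p$ fixes $\omega'x$, then $b$ fixes $\Omega'$ pointwise.
\end{itemize}
\end{theorem}

\begin{proof}
Put $M=\widetilde Q$. The set $\bar\Omega$ of $\Phi(Q)$-orbits on $\Omega$ is an affine space over a quotient $\bar M$ of $M$. For $D\leq B_q$, let $M_D$ be the sum of the irreducible $F$-submodules $V_0$ of $M$ for which $D=\{b\in B_q:[F,b]\leq C_F(V_0)\}$. Since $A$ is abelian, $M=\bigoplus M_D$ is an $A$-invariant decomposition. It induces decompositions $\bar M=\bigoplus\bar M_D$ and $\bar\Omega=\prod\bar\Omega_D$.

Identify $\bar\Omega_D$ with $\bar M_D$ by choosing an origin fixed by $B_{q'}$. If $D\ne B_q$, then $F$ has a unique fixed point on $\bar\Omega_D$. We take this point as origin, so that $B$ acts linearly.

Split each $\bar M_D$ into its homogeneous components $\bar M_\kappa$ under $B_{q'}$. We choose a proper subspace $N_\kappa$ of each. If $D\neq B_q$ and $\bar M_D\ne0$, then by Lemma \ref{proper} the fixed points of the elements of $B_q\setminus D$ span a proper $B$-submodule $V_D$ of $\bar M_D$. Pick one component $\bar M_\kappa$ of $\bar M_D$ not contained in $V_D$, and put $N_\kappa=V_D\cap\bar M_\kappa$. For all other $\kappa$ put $N_\kappa=0$. We require:
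\begin{itemize}
\item[(i)] for each $\kappa$, the $\kappa$-coordinate of $\omega x$ is not in $N_\kappa$.
\end{itemize}
Let $B'$ be the stabilizer of $\Omega'$ in $A_p$. Identify the set of $\Phi(Q)$-orbits on $\Omega'$ with a $B'$-module $\bar M'$ in the same way. We also require:
\begin{itemize}
\item[(ii)] $\omega'x$ has nonzero coordinate in each nontrivial homogeneous component of $\bar M'$.
\end{itemize}

Write $M=Y_1\oplus\dots\oplus Y_m$, where each $Y_j$ is an irreducible $A_{q'}$-submodule of some $M_D$. Each $Y_j$ is homogeneous under $B_{q'}$ and under $B'$. So it affects at most one condition in (i) and at most one in (ii). Attach each condition to the last $Y_j$ that affects it, and choose the components of $x\Phi(Q)$ in order. A condition (i) excludes at most half of $Y_j$. A condition (ii) excludes at most a third, because a nontrivial $B'$-module has at least three elements. Hence all conditions can be met.

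Suppose that $b\in A$ fixes the $\Phi(Q)$-orbit of $\omega x$. An element of $B_{q'}$ fixing a nonzero vector of $\bar M_\kappa$ centralizes $\bar M_\kappa$, so $b_{q'}$ fixes $\bar\Omega$ pointwise. Also $b_q\in D$ whenever $\bar M_D\ne0$. Hence $[R,b_q]=[F,b_q]$ centralizes $\bar M$, and by coprimeness it fixes $\bar\Omega$ pointwise. As it centralizes $\Phi(Q)$, it fixes $\Omega$ pointwise.

Finally, repeat the argument with $\Phi(Q)$ in place of $Q$ and with $R=1$, starting from $\omega x$ and $\omega'x$. This does not disturb (i) and (ii). A $q'$-element fixing the resulting point of $\Omega$ fixes every $\Phi(Q)$-orbit on $\Omega$, and centralizes the quotient of $\Phi(Q)$ that acts regularly on them. By coprimeness it fixes $\Omega$ pointwise. The same reasoning gives (b).
\end{proof}

\section{Noncoprime Hall--Higman type results}

In this section $E$ is a group of prime order or an extraspecial group, $U=E/Z(E)$, and $B$ is an abelian group of automorphisms of $E$ centralizing $Z(E)$. The orders of $E$ and $B$ need not be coprime.

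\begin{definition}
We say that $E$ is \emph{ample} for $B$ if each faithful $\chi\in\mathrm{Irr}(E)$ satisfies the following.
\begin{itemize}
\item[(i)] For $B_0\leq B$, every nonzero $\mathbb{C}EB_0$-module affording a multiple of $\chi$ has a nonzero $B_0$-fixed vector.
\item[(ii)] For $b\in B$ of prime order $s$ and any extension of $\chi$ to $E\langle b\rangle$, every $s$th root of unity is an eigenvalue of $b$ of multiplicity at least $|B|/s$.
\end{itemize}
\end{definition}

Ampleness passes to subgroups of $B$ and implies $\chi(1)\geq|B|$. It holds whenever $|B|\leq2$, since a nontrivial automorphism cannot act as a scalar.

\begin{lemma}\label{estimate}
If $\sum_{1\ne b\in B}|[U,b]|^{-1/2}<1$, then $E$ is ample for $B$.
\end{lemma}

\begin{proof}
Let $\hat\chi$ extend $\chi$ to $E\langle b\rangle$. The endomorphism algebra of the module has a basis indexed by $U$, which $b$ permutes up to scalars. Hence
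\[
|\hat\chi(b)|\leq|C_U(b)|^{1/2}=\chi(1)|[U,b]|^{-1/2}.
\]
Summing over $B_0$ gives (i). If $m$ is one of the multiplicities in (ii), then
\[
sm\geq\chi(1)-\sum_{1\ne a\in\langle b\rangle}|C_U(a)|^{1/2}>\sum_{a\notin\langle b\rangle}|C_U(a)|^{1/2}\geq|B|-s. \qedhere
\]
\end{proof}

\begin{lemma}\label{rank}
Let $E$ be ample for $B$, and let $q\nmid|E|$. Let $\langle b\rangle$ be a cyclic $s$-group acting on $E$ as a subgroup of $B$ of prime order $s$. If $V$ is an $\overline{\F}_qE\langle b\rangle$-module containing a faithful irreducible $E$-module, then $\dim[V,b]\geq|B|/2$.
\end{lemma}

\begin{proof}
We may assume that $V$ is irreducible and faithful for $E$. After rescaling $b$ we may assume $b^s=1$. If $s\ne q$, use (ii).

Let $s=q$. Then $V=V_1\otimes V_0$, where $b$ is trivial on $V_0$ and $V_1$ is irreducible for the extraspecial group $[E,b]$. By Hall and Higman \cite[\S2.5]{HH}, all Jordan blocks of $b$ on $V_1$ have size $q$, except one of size $1$ or $q-1$. In characteristic $0$, the corresponding character of $\langle b\rangle$ is a multiple of the regular character plus or minus a linear character \cite[V.17.13]{Hup}. So the number of blocks of size $q$ on $V$ is the least multiplicity in (ii). Thus $\dim[V,b]\geq(q-1)|B|/q$.
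\end{proof}

Now let $E$ be an extraspecial $q$-group, and let an $r$-group $R$, with $r\ne q$, act on $E$ centralizing $Z(E)$. A faithful $\chi\in\mathrm{Irr}(E)$ has a unique extension to $ER$ whose determinant is trivial on $R$ \cite[Corollary 8.16]{Is}. Let $\psi$ be the restriction of this \emph{canonical extension} to $R$. By uniqueness $\psi$ is rational valued, and by coprimeness $\psi(x)^2=|C_U(x)|$.

\begin{lemma}\label{linear}
Suppose that $Z(R)$ has order $r$ and no fixed points on $U$, and that $R$ is cyclic or extraspecial. Assume that $R$ has exponent $r$ if $r$ is odd, and that $R\not\cong D_8$.
\begin{itemize}
\item[(a)] Every character of $Z(R)$ occurs in $\psi_{Z(R)}$, except that the trivial one is missing when $|R|=r$, $q=2$ and $|U|=(r-1)^2$.
\item[(b)] If $R$ is extraspecial, every nontrivial linear character of $R$ occurs in $\psi$, except possibly in these cases:
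\begin{itemize}
\item[$(\alpha)$] $R\cong Q_8$ and $|U|=3^2$;
\item[$(\beta)$] $|R|=27$ and $|U|=2^6$;
\item[$(\gamma)$] $R\cong2^{1+4}_-$;
\item[$(\delta)$] $R\cong2^{1+6}_-$ and $q=3$.
\end{itemize}
In cases $(\gamma)$ and $(\delta)$, the nontrivial linear constituents form a nonempty set invariant under the orthogonal group of $R/Z(R)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\psi(z)=\pm1$ for $1\ne z\in Z(R)$. So only the trivial character of $Z(R)$ can be missing, and this happens exactly when $r$ is odd and $\psi(1)=r-1$.

Let $R$ be extraspecial of order $r^{1+2n}$, and put $u=|U|^{1/2r}$. The Brauer character of $U$ vanishes off $Z(R)$, so $\psi(x)=\pm u$ for noncentral $x$ of order $r$. For odd $r$ this gives $\psi(1)=u^r\geq2^r$, which completes (a). Let $\psi_0$ be the sum of the linear constituents of $\psi$. Then $\psi_0(1)\geq(u^r-r+1)/r$. Also $\psi_0(x)=\psi(x)$ for noncentral $x$, as $xZ(R)$ is a conjugacy class.

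If $r$ is odd, then $\psi(x)\equiv u^r\pmod r$ forces $\psi(x)=u$ for noncentral $x$. Each nontrivial linear character then has multiplicity $(\psi_0(1)-u)/r^{2n}$. This is positive unless $(u,r)=(2,3)$, which is case $(\beta)$.

Let $r=2$. As $\det\psi=1$, the character $\psi$ takes a single value $v=\pm u$ on noncentral involutions and a single value $w=\pm1$ on elements of order $4$. This gives the asserted invariance. If $|U|>9$, then $\psi_0(1)>1$, so some nontrivial linear character occurs. This settles $Q_8$. For $n\geq2$, the multiplicity of a nontrivial linear character is
\[
2^{-2n}\bigl(\psi_0(1)-v\pm2^{n-1}(v-w)\bigr),
\]
which is positive if $u\geq2^n+3$. Now $U$ is a sum of $m$ irreducible modules of dimension $2^n$, so $u=q^{2^{n-2}m}$. The inequality can fail only if $m=1$ and either $n=2$ or $n=q=3$. If $m=1$, the faithful irreducible representation of $R$ is symplectic, so $R$ has minus type.
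\end{proof}

Next suppose that $C_U(R)=0$ and that $B$ normalizes the action of $R$. Let $L_j$ be the kernels of $R$ on $U$, and put $R_j=R/L_j$. The $L_j$-components of $U$ are mutually orthogonal. So $E$ is a central product of groups on which the $R_j$ act separately. Let $\psi_j$ be the canonical character of $R_j$ on its factor. A \emph{pattern} is a tuple $\sigma=(\sigma_j)$ in which $\sigma_j$ is an irreducible constituent of $\psi_j$. The group $B$ permutes the patterns.

\begin{proposition}\label{pattern}
The group $E$ is ample for $B$ if some pattern $\sigma$ has one of the following properties.
\begin{itemize}
\item[(a)] Its stabilizer $B_\sigma$ is trivial.
\item[(b)] For some $j$, the entry $\sigma_j$ is faithful, $B_\sigma$ normalizes $L_j$ and acts faithfully on $R_j$, and $R_j$ is ample for $B_\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
The canonical extension makes $\hat R=\prod R_j$ act, through the image of $\mathbb{C}E$, on any $EB_0$-module $V$ affording a multiple of $\chi$. By uniqueness $V$ becomes an $\hat RB_0$-module. Its homogeneous components $V_\tau$ under $\hat R$ are indexed by the patterns $\tau$.

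By hypothesis $V_\sigma$ has a nonzero vector fixed by $B_0\cap B_\sigma$. The sum of its translates gives (i). For (ii), consider the $|B:B_\sigma|$ components in the orbit of $\sigma$, each of dimension at least $|B_\sigma|$. If $b\notin B_\sigma$, then $b$ permutes them freely. If $b\in B_\sigma$, each of them contributes at least $|B_\sigma|/s$ to every multiplicity.
\end{proof}

\begin{example}\label{four}
Let $E=Q_8\circ Q_8$ and $R=C_3\times C_3$. Let $B$ be the four-group generated by the interchange of the two factors and by an outer involution acting on both. Each of the four patterns has nontrivial stabilizer. The interchange has trace $\pm2$ in dimension $4$, so $E$ is not ample for $B$. The special stages in the next section serve only to avoid this configuration.
\end{example}

\section{The main theorem}

\begin{theorem}\label{main}
Let an abelian group $A$ act on a solvable group $G$. Suppose that every $A$-invariant subgroup of $G$ has an $A$-invariant Sylow $p$-subgroup for every prime $p$. Then $h(G)\leq\ell(A)+\cc(G;A)$.
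\end{theorem}

\noindent\textit{Proof.} Assume $G\neq1$, fix a tower as in Proposition \ref{tower}, and put $c_i=\cc(P_i;A)$. We shall construct $A$-invariant subgroups $1\ne X_i\leq P_i$, with $X_1=P_1$ and $[X_i,X_{i-1}]=X_i$ for $i\geq2$, together with normal subgroups $K_i$ of $X_i$.

A \emph{kernel of $X_i$} means a kernel of $X_i$ on $\widetilde P_{i+1}$ if $i<h$, and a maximal subgroup if $i=h$. Definition \ref{centered} applies to it with $R=X_{i-1}$. Kernels of $X_1$ are regarded as not centered. We use the following notation:
\begin{itemize}
\item $E_i=X_i/K_i$, \ $U_i=E_i/Z(E_i)$ \ and \ $C_i=C_A(E_i)$;
\item $N_i$ is the intersection of the $X_{i-1}A$-conjugates of $K_i$, and $D_i=C_A(X_i/N_i)$;
\item $Q_i$ is the group induced by $X_i$ on $X_{i+1}$, with $Q_h=X_h$;
\item $R_i$ is the group induced by $X_i$ on $Q_{i+1}$;
\item $X_i^*$ is the preimage of $X_i$ in $S_i$.
\end{itemize}
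Put $X_0=X_0^*=1$ and $C_0=A$, and let $p_0$ be an odd prime different from $p_1$.

\step{(1) The construction.}

Start with any kernel $K_1$. For $i=0,\dots,h-1$, stage $i$ begins with $X_{i+1}$ and a kernel $K_{i+1}$ lying over $K_i$. It consists of a choice and a move.

\smallskip
\emph{The choice.} Put $Y=C_{X_i^*}((D_{i+1})_{p_i'})$. By coprime action, $Y$ and $X_i$ induce the same group on $X_{i+1}/N_{i+1}$. Choose an irreducible $X_{i+1}YA$-submodule $M$ of $\widetilde P_{i+2}$ on which $K_{i+1}$ is a kernel, and put $X_{i+2}=X(M)$. The kernels on $M$ are the $YA$-conjugates of $K_{i+1}$, so $Q_{i+1}=X_{i+1}/N_{i+1}$. Choose a kernel $K_{i+2}$ and conjugate it by $YA$ so that it lies over $K_{i+1}$.

The $Y$-conjugates of $(D_{i+1})_{p_{i+2}}$ generate a $p_{i+2}$-group centralizing $Q_{i+1}$. So Lemma \ref{select} gives
\begin{equation}\label{e1}
[X_{i+2},(D_{i+1})_{p_{i+2}}]=1.
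\end{equation}
At stage $h-1$ nothing is chosen, and $Y=X^*_{h-1}$.

Call stage $i$ \emph{special} if $(p_{i+1},p_{i+2},p_{i+3})=(2,3,2)$. At a special stage we look one layer further before fixing $K_{i+2}$. Choose an irreducible $X_{i+2}X_{i+1}^*YA$-submodule $M'$ of $\widetilde P_{i+3}$ on which $X_{i+2}$ acts nontrivially, and put $X_{i+3}=X(M')$. Choose kernels $K_{i+3}$ and $K_{i+2}$ such that $K_{i+3}$ lies over $K_{i+2}$ and $K_{i+2}$ lies over $K_{i+1}$. At stage $i+1$ we then make no choice and take $Y=X_{i+1}^*$.

At a special stage, the group $\Delta=(D_{i+1})_2$ centralizes $Y$ and $Q_{i+1}$, so $M$ is homogeneous under $\Delta$. Apply Lemma \ref{select} to the $2$-group $C_{X_{i+1}^*\Delta}(X_{i+2})$. We find that
\begin{equation}\label{e2}
C_\Delta(M)\text{ and }[X_{i+1}^*,\Delta]\text{ centralize }X_{i+3}.
\end{equation}
Call the index $i+2$ \emph{exceptional} if stage $i$ is special and the following hold:
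\begin{itemize}
\item $K_{i+3}$ is centered and $|U_{i+3}|=16$;
\item the set $\Sigma$ of kernels under $K_{i+3}$ consists of two subgroups of index $3$;
\item some element of $\Delta$ inverts $M$ and normalizes $K_{i+3}$.
\end{itemize}
By \eqref{e2}, these conditions are unaffected by conjugation under $YX_{i+1}^*$.

In all cases $Y$ normalizes the subgroups $X_j$, $j>i$, chosen so far, and it induces $R_i$ on $Q_{i+1}$.

\smallskip
\emph{The move.} For $i\geq1$ apply Theorem \ref{generic} with $Q=Q_i$ and $R=R_{i-1}$. The point $\omega$ is $K_{i+1}$, or $\Sigma$ if $i+1$ is exceptional. The point $\omega'$ and the prime $p$ are as follows.
\begin{itemize}
\item If $K_{i+2}$ is not centered, then $p=p_{i+1}$, and $\omega'$ is the orbit of $K_{i+2}$ under $X_{i+1}^*C_Y(Q_{i+1})$. If $i+2$ is exceptional, use the orbit of $\Sigma$ instead.
\item If $K_{i+2}$ is centered, $p_{i+2}=2$ and $p_i$ is odd, then $p=2$, and $\omega'$ is the set of kernels under $K_{i+2}$.
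\item Otherwise $\omega'$ is a fixed point.
\end{itemize}
All these points lie in $R_iA$-sets, and $R_i$ is a quotient of $Q_i$. Take an element of $Y$ with the same image in $R_i$ as the resulting element $x$. Conjugate by it all the $K_j$ with $j>i$ chosen so far, and also $\Sigma$. This preserves the relation of lying over. If $i+1$ is exceptional, we then redefine $K_{i+1}$ to be the intersection of the two members of $\Sigma$.

We must check the hypothesis of Theorem \ref{generic}. It is trivial if $i=1$, where $R=1$. It is also trivial if $K_{i+1}$ is centered, since $\Omega$ is then a single point.

Otherwise let $Y^+$ be the group $Y$ of the previous stage. Every element of $B_{p_i}$ fixes the point $\omega'$ of that stage. By part (b) at that stage, $[R_{i-1},B_{p_i}]$ fixes this point too. So every element of $[R_{i-1},B_{p_i}]$ is induced by an element of $Y^+$ stabilizing $\Omega$. An element of $C_{Y^+}(Q_i)$ stabilizing $\Omega$ acts trivially on it, because the automorphism group of a transitive $Q_i$-set is a $p_i$-group. Hence $[R_{i-1},B_{p_i}]$ acts on $\Omega$ as required.

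\step{(2) For $1\leq k\leq h$ the following hold.}
\begin{itemize}
\item[(a)] \textit{If $k$ is exceptional, the stabilizer of $\Sigma$ in $A$ lies in $C_{k-1}$. If $k$ is not exceptional and $K_k$ is not centered, then $N_A(K_k)\leq C_{k-1}$.}
\item[(b)] \textit{$C_k\leq C_{k-1}$, and $(C_{k-1})_{p_k}$ centralizes $X_k$.}
\item[(c)] \textit{If $b\in A_{p_k}$ and $[X_{k-1},b]$ centralizes $E_k$, then $b\in C_k$.}
\item[(d)] \textit{$C_k=D_k$ unless $k$ is exceptional.}
\end{itemize}

\begin{proof}
This is clear for $k=1$. Let $k\geq2$, put $q=p_{k-1}$, and use induction.

(a) Let $b$ fix the point $\omega$ of stage $k-1$, and let $J$ be $\langle b_{q'}\rangle$ or $[R_{k-2},b_q]$. Then $J$ fixes $\Omega$ pointwise, so $[Q_{k-1},J]J$ fixes $\omega$. Suppose $\omega=K_k$. Then $[Q_{k-1},J]=[Q_{k-1},J,J]$ centralizes $Z(E_k)$, whose automorphism group is abelian. Suppose $\omega=\Sigma$. Then $[Q_{k-1},J]J$ is generated by elements of odd order. It permutes the four characters with kernel in $\Sigma$ as a subgroup of $D_8$, so it fixes them. In both cases Lemma \ref{over} shows that $J$ centralizes $E_{k-1}$. Thus $b_{q'}\in C_{k-1}$, and $b_q\in C_{k-1}$ by (c) for $k-1$.

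(b) If $K_k$ is centered, then $[X_{k-1},C_k]$ centralizes $E_k$, so $C_k\leq C_{k-1}$ by Lemma \ref{over}. Otherwise use (a). The second claim follows from \eqref{e1} and (d) for $k-1$, unless $X_k$ was chosen as $X(M')$. In that case $(C_{k-1})_2\leq\Delta$ centralizes a nonzero quotient of the homogeneous $\Delta$-module $M$. So it centralizes $M$, and \eqref{e2} applies.

(c) Lemma \ref{over} gives $b\in C_{k-1}$. Now use (b).

(d) Let $b\in C_k$. It suffices to show that $[X_{k-1},b]$ centralizes $E_k$, for then $b$ centralizes every conjugate of $E_k$. This is clear if $K_k$ is centered. Otherwise $b_q\in C_{k-2}$ centralizes $X_{k-1}$, by (b). The group $[X_{k-1},b_{q'}]$ normalizes $K_k$, as in (a). It equals its own commutator with $b_{q'}$, so it centralizes $E_k$.
\end{proof}

For nonexceptional $k$, let $A_k$ be the centralizer of $Z(E_k)$ in $N_A(K_k)$, and put $B_k=A_k/C_k$. Thus $A_k$ is the stabilizer of each faithful irreducible character of $E_k$. (An index $k$ on $A$ always has this meaning; Sylow subgroups of $A$ are indexed by the letters $p,q$ or by the prime $2$.)

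\step{(3) Suppose that $k-1$ is not exceptional, $|E_{k-1}|=3$, $p_k=2$ and $K_k$ is centered. Let $b_0$ be a $2$-element of $A$ that normalizes $K_k$ and inverts $E_{k-1}$. Then every kernel $L$ under $K_k$ has index $3$, and $b_0$ inverts $X_{k-1}/L$. If there are exactly two such kernels and $|U_k|=16$, then every $2$-element of $N_A(K_k)$ lies in $C_{k-2}$.}

\begin{proof}
If $p_{k-2}=2$, stage $k-3$ was special. All kernels on the irreducible module $M'$ have index $3$. By (2a) we have $b_0\in\Delta$, so $b_0$ inverts the homogeneous module $M$. The last hypothesis would make $k-1$ exceptional, so it cannot hold.

Let $p_{k-2}$ be odd. As in (2a), $[X_{k-2},b_0]$ centralizes $E_{k-1}$. So $b_0$ inverts all $X_{k-2}A$-conjugates of $E_{k-1}$, which gives the first claim. A $2$-element $b$ normalizing $K_k$ fixes the point $\omega'$ of stage $k-2$. Hence the group $[Q_{k-2},b]$, which has odd order, stabilizes the pair of kernels and therefore centralizes $E_{k-1}$. Lemma \ref{over} gives $b\in C_{k-2}$.
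\end{proof}

\step{(4) If $E_k$ is extraspecial, then $N_A(K_k)/C_k$ has a regular orbit on the nontrivial linear characters of $E_k$. In particular it acts faithfully on $U_k$.}

\begin{proof}
We may assume $N_A(K_k)\neq C_k$. Apply Theorem \ref{generic} to the operator group $N_A(K_k)$, with $Q=\mathrm{Irr}(U_k)$ acting on itself by translations and with $R$ induced by $X_{k-1}$. Put $q=p_k$. We obtain a character such that, if $b$ fixes it, then $b_{q'}$ and $[X_{k-1},b_q]$ centralize $U_k$. So $b_{q'}\in C_k$. Also $b_q\in C_k$, by (2c) if $K_k$ is centered and by (2a) and (2b) otherwise.
\end{proof}

\step{(5) Suppose that $k\geq2$, that neither $k-1$ nor $k$ is exceptional, and that $c_k=0$. Put $q=p_k$. If $E_{k-1}$ is ample for $(B_{k-1})_{q'}$, then $(C_{k-1})_{q'}$ has no fixed points on the $K_{k-1}$-component of $\widetilde X_k$, and $C_k\ne C_{k-1}$.}

\begin{proof}
Otherwise, over $\overline{\F}_q$, these fixed points would contain a nonzero module for the $q'$-group $E_{k-1}(B_{k-1})_{q'}$ that is homogeneous and faithful for $E_{k-1}$. By ampleness it has a nonzero vector fixed by $(A_{k-1})_{q'}$. The distinct $A_{q'}$-translates of this vector lie in distinct homogeneous components. Their sum is nonzero and fixed by $A_{q'}$, contrary to $c_k=0$.

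Finally, $C_k=D_k$ centralizes $X_k/N_k$. This group has an $X_{k-1}$-composition factor with kernel $K_{k-1}$, so $C_k\neq C_{k-1}$.
\end{proof}

In (6) and (7), $K_k$ is centered and $k-1$ is not exceptional. We apply Section 4 with $E=E_k$ and $R=X_{k-1}$. We write $q=p_k$ and $r=p_{k-1}$, and $\psi$ denotes the character $\psi_j$ belonging to the kernel $K_{k-1}$.

\step{(6) Let $B\leq B_k$ meet $C_{k-1}/C_k$ trivially, and put $B^0=N_B(K_{k-1})$. Then $E_k$ is ample for $B$ in each of the following cases.}
\begin{itemize}
\item[(a)] \textit{$E_{k-1}$ is cyclic, unless $B$ is a four-group and all hypotheses of (3), including the last, hold.}
\item[(b)] \textit{$E_{k-1}$ is extraspecial and ample for $C_{B^0}(Z(E_{k-1}))$.}
\item[(c)] \textit{$E_{k-1}$ is extraspecial and $\psi$ has a linear constituent with trivial stabilizer in $B^0$.}
\end{itemize}

\begin{proof}
Note that $B^0$ acts faithfully on $E_{k-1}$. Let $\mathcal J$ be the $B$-orbit of $K_{k-1}$. We use Proposition \ref{pattern} and Lemma \ref{linear}(a). In (b), take a pattern with a faithful entry at $K_{k-1}$ and linear entries elsewhere in $\mathcal J$. In (c), take the given linear entry at $K_{k-1}$ and faithful entries elsewhere in $\mathcal J$.

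In (a), $B$ permutes semiregularly the nontrivial characters with kernel in $\mathcal J$. If $\psi$ contains the trivial character, take a pattern with exactly one nontrivial entry in $\mathcal J$. So let $q=2$, let the possible entries in $\mathcal J$ be the $r-1$ nontrivial characters, and suppose that no pattern has trivial stabilizer.

Take two choices $\sigma,\sigma'$ of entries on $\mathcal J$ that differ only at $j$. They are fixed by elements $f,f'\ne1$ respectively, and these move every member of $\mathcal J$. Then $\sigma^{f'}$ differs from $\sigma$ exactly at $j$ and $j^{f'}$, and $f$ preserves this pair. So $g=f^{-1}f'$ lies in $B^0$. Since $\sigma^g=\sigma^{f'}\neq\sigma$, the element $g$ is nontrivial and changes every entry. Hence $|\mathcal J|=2$.

A nonidentity element fixing some choice is now an involution outside the cyclic subgroup $B^0$ of index $2$. There are at most two such involutions, and each fixes $r-1$ of the $(r-1)^2$ choices. It follows that $r=3$, that $B$ is a four-group, and that $B^0=\langle b_0\rangle$ inverts $E_{k-1}$. Each of the other two involutions generates the stabilizer of some choice.

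If $K_k$ lay over a third kernel, then by (3) we could choose the entries outside $\mathcal J$ so that $b_0$ does not fix them. These entries are fixed by at most one of the other two involutions, so we would obtain a pattern with trivial stabilizer. Thus there are just two kernels, and $|U_k|=16$.
\end{proof}

Let $\theta$ be a constituent of $U_k\otimes\overline{\F}_q$ with kernel $K_{k-1}$. If $C_{k-1}\leq A_k$, let $\gamma$ be a character of $(C_{k-1})_{q'}$ occurring on the $\theta$-homogeneous component, and let $U_\gamma$ be the $\gamma$-eigenspace of $U_k\otimes\overline{\F}_q$. Let $\Theta$ be the set of $A$-conjugates of $\theta$ occurring in $U_\gamma$.

\step{(7) Suppose that $c_k=0$, $C_{k-1}\leq A_k$ and $(A_{k-1})_{q'}\leq A_k$. Then $\Theta$ contains at least two $B_k$-orbits.}

\begin{proof}
Let $\zeta\colon X_k'\to\F_q$ be a homomorphism with kernel $K_k\cap X_k'$. Its stabilizer in $A$ is $A_k$. Since $c_k=0$, we have $\sum_{a\in A_{q'}}\zeta^a=0$.

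Regard $\zeta^a([x,y])$ as a bilinear form on $V=\widetilde X_k\otimes\overline{\F}_q$, and let $V_0$ be the $(\theta,\gamma)$-component of $V$. This form is nonzero on $V_0\times V$ exactly when $\theta^{a^{-1}}\in\Theta$. If $\Theta$ is a single orbit, this means that $a\in(A_{k-1}A_k)_{q'}=(A_k)_{q'}$. The sum is then a nonzero multiple of the form of $\zeta$ on $V_0\times V$, a contradiction.
\end{proof}

Put
\[
e_k=\ell(A:C_k)+c_1+\dots+c_k-k,\qquad e_0=0.
\]
We prove the following by induction on the nonexceptional indices $k\geq1$:
\[
(*)\qquad e_k\geq0,\text{ and if }e_k=0\text{ then }E_k\text{ is ample for }B_k.
\]
For $k=1$ this is clear, since $P_1$ is irreducible and $B_1=1$.

\step{(8) Statement $(*)$ holds if $k-1$ is exceptional.}

\begin{proof}
The index $k-2$ is not exceptional. There is a $2$-element $b_0\in C_{k-2}\setminus C_k$ that normalizes $K_k$ and inverts $E_{k-1}$. Put $H=(C_{k-2})_{2'}$. We claim that $H\not\leq C_k$ if $c_k=0$.

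Let $L\in\Sigma$ lie over $K_{k-2}$. Apply Theorem \ref{generic} with $Q=Q_{k-2}$, $R=1$ and $\omega=L$. As in (2a), we get $y\in X_{k-2}^*$ such that $N_{A_{2'}}(L^y)\leq H$. Since $H$ centralizes $Q_{k-2}$, we may take $y$ to commute with $H$. If $H\leq C_k$, then $H$ has a nonzero fixed vector in the $L$-component of $\widetilde X_k$, and hence in the $L^y$-component. The sum of its $A_{2'}$-translates shows that $c_k>0$. This proves the claim.

It follows that $e_k\geq e_{k-2}\geq0$, and that $|C_{k-2}/C_k|_2=2$ if $e_k=0$. By (2a), $B_k\leq C_{k-2}/C_k$. An element of odd order in $B_k$ acts on each of the two components of $U_k$, which have order $4$. There it commutes with the involution induced by $b_0$, so it is trivial. Thus $e_k=0$ forces $|B_k|=2$, and $E_k$ is ample.
\end{proof}

From now on $k\geq2$ and neither $k-1$ nor $k$ is exceptional. Put $Z=C_{k-1}/C_k$ and $q=p_k$. By (2b), $Z$ is a $q'$-group. We have
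\begin{equation}\label{e3}
e_k=e_{k-1}+\ell(Z)+c_k-1.
\end{equation}
If $e_{k-1}=c_k=0$, then $Z\ne1$ by (5). So $e_k\geq0$. Assume $e_k=0$. We must prove that $E_k$ is ample for $B_k$.

\step{(9) This holds if $K_k$ is not centered.}

\begin{proof}
By (2a), $B_k\leq Z$. If $B_k\ne1$, then \eqref{e3} gives $B_k=Z$ and $e_{k-1}=c_k=0$. So $C_{k-1}$ centralizes $Z(E_k)$. But $Z(E_k)$ is a quotient of the $K_{k-1}$-component of the module $W$ of Definition \ref{centered}. This contradicts (5).
\end{proof}

\step{(10) This holds if $K_k$ is centered and $e_{k-1}=0$.}

\begin{proof}
Here $E_{k-1}$ is ample for $B_{k-1}$, and $|Z|$ is $1$ or a prime. Suppose first that $Z\cap B_k=1$. Then (6a) or (6b) applies, unless $B_k$ is the excluded four-group. In that case (3) gives $B_k\leq C_{k-2}/C_k$. Then $\ell(C_{k-2}:C_{k-1})\geq2$, and so $e_{k-1}>e_{k-2}\geq0$, a contradiction.

Now let $Z\leq B_k$ have prime order $p$, and put $n=|B_k:Z|$. Then $c_k=0$, and by (5), $\gamma$ is a nontrivial character of $Z$. If $(A_{k-1})_{q'}\leq A_k$, then $\Theta$ contains two $B_k$-orbits by (7). If not, $A_{k-1}\cap A_k$ is proper in $A_{k-1}$. Either way,
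\[
|\Theta|\,|B_{k-1}|\geq2n .
\]
Since $\theta(1)\geq|B_{k-1}|$, we get $\dim U_\gamma\geq2n$.

We claim that $\dim[U_\gamma,b]\geq n$ for $b\in B_k\setminus Z$. Passing to a power, we may assume that $b$ has prime power order and has prime order modulo $Z$. If $b$ moves $\theta$, it moves every member of $\Theta$, and the claim is clear. Otherwise apply Lemma \ref{rank} to each member of $\Theta$.

Let $t$ be the least power $q^d>1$ that is congruent to $1$ modulo $p$, so that $t\geq p+1$. Counting the $d$ Galois conjugates of $\gamma$, we get $|[U_k,b]|\geq t^{2n}$ for $1\neq b\in Z$, and $|[U_k,b]|\geq t^n$ for $b\notin Z$. The sum in Lemma \ref{estimate} is therefore at most
\[
(p-1)t^{-n}+p(n-1)t^{-n/2}.
\]
For $n\leq 2$ this is at most $\max\bigl\{\frac{p-1}{p+1},\ \frac{p-1}{(p+1)^2}+\frac{p}{p+1}\bigr\}<1$. For $n\geq3$ it is at most $t^{-2}+2(t-1)t^{-3/2}<1$.
\end{proof}

\step{(11) This holds if $K_k$ is centered and $e_{k-1}>0$.}

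\begin{proof}
By \eqref{e3}, $Z=1$ and $c_k=0$. By (5), $E_{k-1}$ is not ample for $(B_{k-1})_{q'}$. In particular $E_{k-1}$ is extraspecial. Put $N=N_A(K_{k-1})/C_{k-1}$, which is faithful on $U_{k-1}$ by (4). If $\psi$ contains all nontrivial linear characters, then (4) and (6c) finish the proof. It remains to treat the four cases of Lemma \ref{linear}(b).

$(\alpha)$ Here $N\leq GL_2(2)$ and $q=3$, so $|(B_{k-1})_{q'}|\leq2$. This gives ampleness, a contradiction.

$(\beta)$ Here $q=2$, and $N$ is an abelian subgroup of $GL_2(3)$ containing an element of order $3$. So $N=B_{k-1}$ has order $3$ or $6$. Put $B^0=B_k\cap N$ and $m=|B_k:B^0|$. If $|B^0|\leq2$, use (6b).

Otherwise (7) applies. So $K_k$ lies over at least $2m$ conjugates of $K_{k-1}$, and each corresponding component of $U_k$ has dimension at least $6$. As in (5), $c_k=0$ implies that the elements of order $3$ in $B^0$ have no fixed points on these components. An involution of $B^0$ has commutator space of dimension at least $2$ on each. An element outside $B^0$ moves all of them. The sum in Lemma \ref{estimate} is thus at most
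\[
2^{-2m}+4\cdot2^{-6m}+6(m-1)2^{-3m}<1.
\]

$(\gamma)$ The group $X_{k-2}$ acts on $U_{k-1}$ without fixed points, as a subgroup of odd order of $O_4^-(2)\cong S_5$. So it induces an irreducible group of order $5$, and the linear constituents of $\psi$ span $\mathrm{Irr}(U_{k-1})$. The abelian group $N$ normalizes this group of order $5$, so $N$ is cyclic of prime power order. Hence one of these constituents has trivial stabilizer, and (6c) applies.

$(\delta)$ Here $q=3$ and $N=B_{k-1}\leq O_6^-(2)$, a group of order $2^7\cdot3^4\cdot5$. Its elements of order $5$ fix nonzero vectors and normalize no nontrivial $3$-subgroup. So $X_{k-2}$ induces a $3$-group and $5\nmid|N|$. Thus $E_{k-1}$ is not ample for the Sylow $2$-subgroup $T$ of $N$.

By (2b), $T$ meets $C_{k-2}/C_{k-1}$ trivially. So $K_{k-1}$ is centered, by (2a). As $|U_{k-1}|=64$, the index $k-2$ is not exceptional, and we may apply (6) to $T$ at level $k-1$. By (6a), (6c), (4) and Lemma \ref{linear}, the group $E_{k-2}$ is extraspecial of order $27$. It acts irreducibly on $U_{k-1}$, with endomorphism field $\F_4$.

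By (6b) and (4), $T$ has a subgroup of order at least $4$ acting faithfully on $U_{k-2}$ inside $SL_2(3)$. So $T$ induces an element of order $4$ there, and the centralizer of such an element in $GL_2(3)$ is cyclic of order $8$. By (4), the kernel of $N$ on $U_{k-2}$ centralizes $E_{k-2}$, so it consists of scalars of $\F_4$. Hence $N$ has a unique involution, and its other elements of prime order fix no nontrivial linear character of $E_{k-1}$. The linear constituents of $\psi$ span $\mathrm{Irr}(U_{k-1})$, by irreducibility, so the involution moves one of them. Now (6c) applies.
\end{proof}

\step{(12) Conclusion.} We have proved $(*)$. The index $h$ is not exceptional, so $e_h\geq0$. By Proposition \ref{tower}(c),
\[
h\leq\ell(A:C_h)+c_1+\dots+c_h\leq\ell(A)+\cc(G;A).
\]
This proves the theorem. \qed

\begin{corollary}\label{fpf}
If an abelian group $A$ acts on a group $G$ with $C_G(A)=1$, then $G$ is solvable and $h(G)\leq\ell(A)$.
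\end{corollary}

\begin{proof}
A finite group with a nilpotent fixed point free group of automorphisms is solvable \cite{BH}. This is our only use of the classification of finite simple groups. For every $A$-invariant $H\leq G$, the group $A$ is a Carter subgroup of $HA$. Hence $H$ has $A$-invariant Sylow subgroups \cite[Lemma 8.1]{Dade}. Carter subgroups map onto Carter subgroups in quotients, so $\cc(G;A)=0$. Apply Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{good}
If the action of an abelian group $A$ on a solvable group $G$ is good, then $h(G)\leq\ell(A)+\ell(C_G(A))$.
\end{corollary}

\begin{proof}
By \cite[Propositions 2.2 and 2.6]{EGJ}, every $A$-invariant subgroup has $A$-invariant Sylow subgroups, and $C_G(A)$ covers every trivial $A$-composition factor. So Theorem \ref{main} applies, and $\cc(G;A)\leq\ell(C_G(A))$.
\end{proof}

\end{document}
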